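# Alexander's theorem with few crossings

Claude

*Autonomous unpublished manuscript*

**Abstract.** We first prove that every oriented link with a diagram of $n$ crossings is the closure of a braid with at most $62\,n^{3/2}$ crossings. This improves the quadratic bound of Yamada and Vogel. We then give a finer bound for diagrams of small pathwidth. Finally we show that both bounds are optimal up to constant factors, even for knots. In particular, braid length is not bounded by any linear function of the crossing number.

## 1. Overview

Alexander [A] proved in 1923 that every oriented link is the closure of a braid. The *braid length* $\ell(K)$ of a link $K$ is the least number of crossings in such a braid (see [VC]). It is at least the crossing number $c(K)$, and one asks how much larger it can be.

Vogel [V], refining Yamada's construction [Y], turned a diagram with $n$ crossings and $s$ Seifert circles into a braid with at most $n+(s-1)(s-2)$ crossings; see also [BB, §2.2]. Since $s$ can be of order $n$, this bound is quadratic. So is the bound in terms of braid index and genus that comes from Ito's work [I]. The Yamada–Vogel process remains the standard way of passing from diagrams to braids in algorithms, for instance in [PL]. As far as we know, no subquadratic upper bound and no superlinear lower bound has been proved.

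We determine the order of growth. There is a constant $\delta>0$ such that, for all $n\ge3$,
$$\delta\, n^{3/2}\ \le\ \max\{\ell(K): c(K)\le n\}\ \le\ 62\,n^{3/2},$$
whether the maximum is taken over links or over knots (Theorems 2.3 and 5.6).

The upper bound rests on the *$L$-moves* of Lambropoulou and Rourke [LR]. In their braiding process an upward arc lying entirely over, or entirely under, the rest of the diagram is exchanged for two vertical strands running to the top and bottom. Different arcs can be treated independently. They used this independence to prove Markov's theorem. We use it to count crossings: the cost of eliminating an arc is at most the number of times one vertical line meets the diagram. We therefore need a picture of the link with $O(n)$ such arcs in which every vertical line meets $O(\sqrt n)$ strands. We construct one in §§3 and 4.¹

The lower bound is proved in §5. For links it comes from the linking numbers of a square piece of chain mail. For knots we replace the components by colourings and the linking numbers by triple cup products. Our examples are obtained by tying Borromean braids into a connected sum, in the pattern of a grid.

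¹ For rectangular diagrams whose vertical arcs all pass over, the process of [LR] agrees with Cromwell's passage from arc presentations to braids [C]. Our way of taking up crossings one at a time is related to the edge contractions of Bae and Park [BP] and the vertex levellings of No, Oh and Yoo [NOY], who bound the number of arcs or strands. Recursive use of planar separators to obtain layouts of small width is standard in graph theory.

## 2. Diagrams, orderings and the $L$-moves

Links are oriented and piecewise linear. A braid on $b$ strands runs downwards and is given by a word in $\sigma_1^{\pm1},\dots,\sigma_{b-1}^{\pm1}$. Its *length* is the number of letters. We regard a connected link diagram with at least one crossing as a 4-valent plane graph whose vertices are the crossings.

**Definition 2.1.** An ordering $v_1,\dots,v_n$ of the crossings is *connected* if every $v_i$ with $i>1$ is joined by an edge to an earlier crossing. An edge is *cut at time $i$* if exactly one of its ends lies in $\{v_1,\dots,v_i\}$. The *width* of the ordering is the largest number of edges cut at one time.

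A *rectangular diagram* is a link diagram made of horizontal and vertical arcs, no two of them collinear. Each vertical arc is required to pass either over all the arcs it crosses or under all of them, and is labelled $o$ or $u$ accordingly. A vertical arc oriented upwards is an *up-arc*. The *load* of a vertical arc $a$ is the number of horizontal arcs whose interiors meet the whole vertical line through $a$.

**Definition 2.2 ($L$-move on an up-arc).** Let $a$ be an up-arc from $Q$ to $P$. Delete $a$. In the same vertical line, add an arc from the top of the picture down to $P$ and an arc from $Q$ down to the bottom. The new arcs both pass over everything if $a$ is labelled $o$, and both pass under everything if it is labelled $u$.

This is the elimination of an up-arc in [LR, §3], in the case where the sliding triangle used there is degenerate. The next two sections prove the following theorem.

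**Theorem 2.3 (Alexander's theorem with few crossings).** *An oriented link which has a diagram with $n$ crossings is the closure of a braid of length at most $62\,n^{3/2}$.*

## 3. The braiding process

The process has two stages. A connected ordering first gives a rectangular diagram with small loads. The $L$-moves then turn this into a braid.

**Lemma 3.1.** *Let $D$ be a connected diagram with $n\ge2$ crossings and a connected ordering of width $w$. Then its link has a rectangular diagram with $2n+2$ vertical arcs. The leftmost and rightmost have load $0$, and all the others have load at most $w$.*

**Proof.** We move a vertical line $\lambda$ from left to right, changing the diagram as we go. After step $i$ the following will hold.

* To the left of $\lambda$ the diagram is rectangular. It reaches $\lambda$ in horizontal arcs, which we call *ends*.
* To the right of $\lambda$ is a tangle diagram made of the crossings $v_{i+1},\dots,v_n$ and the edges of $D$ incident with them. Each edge cut at time $i$ starts from one end, and there are no other ends.

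To begin, choose an edge at $v_1$. After an isotopy of $D$ in the 2-sphere, it borders the unbounded region. Pull a piece of it out to the left, in the shape of a vertical arc with two horizontal arcs leaving to the right. Put $\lambda$ across these two arcs. There are now two ends, and at least one leads to $v_1$.

Step $i$ consists of the two operations pictured below.

```
   ──────────────────────────────
           ┌─────────────────────
   ────────┼─────────────────────
           └─────────┐
   ──────────────────│───────────
   ──────────────────┘
          (a)       (b)
```

*(a) Bringing in the crossing.* Since the ordering is connected, some edge runs from an end to $v_i$. There are no crossings in its interior. An isotopy of the right half-plane, supported near this edge, therefore shrinks it to a short horizontal segment, with the other three half-edges at $v_i$ trailing behind.

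Arrange that the strand containing this segment continues horizontally through $v_i$. Make the other strand a short vertical arc which turns right at both endpoints. This vertical arc contains just one crossing, which determines its label. Move $\lambda$ past it. The number of ends increases by two.

*(b) Closing up edges.* The right half-plane may now contain crossing-free arcs with both endpoints on $\lambda$. They come from the remaining edges that join $v_i$ to itself or to earlier crossings.

Such an arc bounds a disc in the plane together with a vertical segment just to the right of $\lambda$. Lift this disc above the rest of the link and slide the arc across it. The arc becomes a vertical arc labelled $o$, crossing only the horizontal arcs between its endpoints. Move $\lambda$ past it. The number of ends decreases by two. Repeat until no such arc remains.

The two conditions now hold for $i$. By general position, no two of the arcs drawn are collinear.

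Suppose there were $m$ ends before step $i$. The vertical arc created in (a) has load $m$, and each one created in (b) has load at most $(m+2)-2=m$. For $i>1$ we have $m\le w$. For $i=1$ we have $m=2\le w$, since the number of edges cut at time 1 is even and nonzero.

We start with two ends, perform (a) exactly $n$ times and finish with no ends. So (b) is performed $n+1$ times, and there are $1+n+(n+1)$ vertical arcs. No horizontal arc passes the first or the last. $\square$

**Lemma 3.2.** *Suppose that the loads of the vertical arcs of a rectangular diagram add up to $\Lambda$. Then its link is the closure of a braid of length at most $\Lambda/2$.*

**Proof.** Perform the $L$-move on every up-arc, and tilt each horizontal arc slightly downwards in the direction of its orientation. All arcs now descend, so the result is a braid.

Its closure is the original link, by the argument of [LR, §3], which we recall. Each pair of new endpoints may be joined within the plane perpendicular to the diagram through their vertical line. The closing arc may run in front of the braid or behind it, since the two choices differ by an isotopy through the point at infinity. Choose the front for label $o$ and the back for label $u$. The two new arcs, the closing arc and the deleted up-arc then bound a disc in that plane whose interior misses the link. Different up-arcs give different planes. Sliding across all these discs restores the original link.

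For a vertical arc $a$, let $\operatorname{in}(a)$ be the number of horizontal arcs crossing $a$. Let $\operatorname{out}(a)$ be the number crossing the rest of its vertical line. Their sum is the load of $a$, and our braid has length
$$\sum_{a\text{ downward}}\operatorname{in}(a)+\sum_{a\text{ upward}}\operatorname{out}(a).$$
Now rotate the rectangular diagram through $\pi$ in its plane. This preserves the link type, the labels and the numbers $\operatorname{in}(a)$ and $\operatorname{out}(a)$, while it interchanges upward and downward arcs. The two braids obtained in this way have lengths adding up to $\Lambda$, and we take the shorter. $\square$

The two lemmas give the following.

**Corollary 3.3.** *If $K$ has a connected diagram with $n\ge 2$ crossings and a connected ordering of width $w$, then $\ell(K)\le nw$.* $\square$

## 4. Proof of Theorem 2.3

It remains to find a connected ordering of small width. We use the separator theorem of Lipton and Tarjan [LT]:

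*The vertices of a planar graph with $m$ vertices can be partitioned into sets $A,B,S$ such that no edge joins $A$ to $B$, $\ |A|,|B|\le 2m/3$, and $|S|\le2\sqrt{2m}$.*

**Lemma 4.1.** *A connected diagram with $n$ crossings has a connected ordering of width at most $62\sqrt n$.*

**Proof.** Apply the separator theorem to the diagram, then to the subgraphs induced on $A$ and $B$, and so on. Call the nonempty sets to which it is applied *clusters*. The clusters containing a given crossing form a chain, with sizes at most $n,\ \frac23n,\ (\frac23)^2n,\dots$

An edge *belongs to* the smallest cluster containing both its ends. At least one of those ends lies in the separator of that cluster. So at most $8\sqrt{2|X|}$ edges belong to a cluster $X$.

Choose $v_1$ arbitrarily. Once $v_1,\dots,v_i$ have been chosen, with $i<n$, call a crossing *available* if it is unchosen and adjacent to a chosen one. Among the clusters containing $v_i$, take the smallest that contains an available crossing, and let $v_{i+1}$ be such a crossing. This is possible because the diagram is connected, and the resulting ordering is connected.

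We claim that an edge cut at time $i$ belongs to a cluster containing $v_i$. Let the edge belong to $X$, and let its ends be $v_j$, with $j\le i$, and the unchosen crossing $u$. Then $u\in X$ is available at all times from $j$ to $i$. Hence, for $j\le k<i$, our rule shows that $v_k\in X$ implies $v_{k+1}\in X$. Since $v_j\in X$, the claim follows.

The number of edges cut at any time is therefore at most
$$8\sqrt{2n}\,\sum_{k\ge0}(2/3)^{k/2}=\frac{8\sqrt2}{1-\sqrt{2/3}}\,\sqrt n<62\sqrt n.\qquad\square$$

For a connected diagram with $n\ge2$, Theorem 2.3 follows from Corollary 3.3 and Lemma 4.1. A connected diagram with $n\le1$ represents the unknot. For a disconnected diagram, braid its connected pieces separately and place the braids side by side. Since $\sum n_i^{3/2}\le(\sum n_i)^{3/2}$, the theorem is proved. $\square$

### 4.1 A comment on the algorithm

The braid can be found in polynomial time. The separators are computed by the algorithm of [LT]. In Lemma 3.1 one only has to record the horizontal arcs in order of height, and the braid word is read off from that order. For a connected diagram the braid has one strand for each up-arc, hence at most $2n+1$ strands.

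### 4.2 A version for thin diagrams

A *path decomposition* of a graph is a sequence of sets of vertices $X_1,\dots,X_r$ with two properties: every vertex occurs in a nonempty run of consecutive sets, and the ends of every edge occur together in some set. The *pathwidth* is the least possible value of $\max|X_i|-1$.

**Theorem 4.2.** *If $K$ has a diagram with $n$ crossings and pathwidth $k$, then $\ell(K)\le8(k+1)n$.*

**Proof.** As before, we may assume that the diagram is connected and $n\ge2$. Dereniowski [D] proved that a connected graph of pathwidth $k$ has a path decomposition in which $|X_i|\le2k+2$ and $X_1\cup\dots\cup X_i$ induces a connected subgraph for every $i$.

There is therefore a connected ordering which lists $X_1$, then the new vertices of $X_2$, and so on. While we are listing $X_i$, the earlier end of any cut edge occurs both in a set of index at most $i$ and in a set of index at least $i$. So it lies in $X_i$. The width is thus at most $4(2k+2)$, and Corollary 3.3 applies. $\square$

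## 5. Sharpness of the results

Throughout this section $2\le p\le q$, and $\Gamma$ is the grid graph with $p$ rows, $q$ columns and $N=pq$ vertices. We construct links, and then knots, with $O(N)$ crossings and braid length at least $pN/20$. We begin with a familiar property of grids.

**Lemma 5.1.** *If at most $d$ vertices are deleted from $\Gamma$, where $d<p$, then what remains contains a connected set of at least $N-d^2$ vertices.*

**Proof.** At least one row and one column are intact, so the union of all intact rows and columns is connected. A vertex outside this union lies in one of at most $d$ damaged rows and in one of at most $d$ damaged columns. $\square$

For a braid word on $b$ strands, let $e_i$ be the number of letters $\sigma_i^{\pm1}$, and put $e_0=e_b=0$. Call $i$ *narrow* if $e_i<p/8$. We draw the closure with positions $1,\dots,b$ on concentric circles, position 1 being innermost.

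In the next lemma, $h_i$ should be thought of as the amount of the link lying beyond position $i$.

**Lemma 5.2.** *Suppose there are numbers $h_0=N,\ h_1,\dots,h_b=0$ such that*

1. *for every narrow $i$, either $h_i\le N/16$ or $h_i\ge13N/16$;*
2. *for all $i<j$, we have $h_i-h_j\le j-i+e_j$.*

*Then the word has length at least $pN/20$.*

**Proof.** Both $0$ and $b$ are narrow. So there are narrow indices $i<j$, with no narrow index between them, for which $h_i\ge13N/16$ and $h_j\le N/16$. We have $e_j<p/8\le N/16$ and $1\le N/4$. By (2),
$$j-i-1\ \ge\ \frac{3N}4-\frac N{16}-\frac N4=\frac{7N}{16}.$$
Each index strictly between $i$ and $j$ contributes at least $p/8$ letters. The length is therefore at least $7pN/128>pN/20$. $\square$

### 5.1 The lower bound for links

Place the vertices of $\Gamma$ at integer points, draw a circle of radius $3/5$ about each, and choose the crossings so that the diagram alternates. Call the resulting link $L_{p,q}$. It has fewer than $4N$ crossings. Components at adjacent vertices form a clasp, so their linking number is $\pm1$.

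**Theorem 5.3.** *For every orientation, $\ell(L_{p,q})\ge p^2q/20$. In particular, the alternating links $L_{p,p}$ satisfy $\ell\ge c^{3/2}/160$.*

**Proof.** Take any braid word with this closure. Let $h_i$ be the number of components that stay in positions greater than $i$.

Say that a component *straddles* $i$ if it visits both a position at most $i$ and a position greater than $i$. Such a component moves from $i$ to $i+1$ at some letter $\sigma_i^{\pm1}$. So at most $e_i$ components straddle $i$.

Linked components must cross each other. Hence two adjacent components, neither of which straddles $i$, lie on the same side of $i$. If $i$ is narrow, Lemma 5.1 now puts at least $N-p^2/64\ge63N/64$ components on one side. This gives condition (1) of Lemma 5.2.

A component counted by $h_i$ but not by $h_j$ either straddles $j$ or stays in positions $i+1,\dots,j$. There are at most $e_j$ of the first kind. There are at most $j-i$ of the second, since each occupies a position at the top of the braid. This gives condition (2). $\square$

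### 5.2 The lower bound for knots

Let $F$ be the field with seven elements and put $t=2$, so that $t^3=1$. Let $X$ be the exterior of an oriented knot $K$. Write $F_t$ for the local system on $X$ in which a loop $g$ acts by $t^{\operatorname{lk}(g,K)}$, and put
$$V(K)=H^1(X;F_t).$$

A crossed homomorphism $f:\pi_1X\to F_t$ is determined by its values on the Wirtinger generators of a diagram. These values form a *colouring*: at a crossing with relation $c=aba^{-1}$ they satisfy
$$f(c)=(1-t)f(a)+tf(b).$$
The principal crossed homomorphisms are the constant colourings. Thus, for any diagram, $V(K)$ is the space of colourings modulo constants.

The meridian acts nontrivially, so $H^*(\partial X;F_t)=0$ and $V(K)\cong H^1(X,\partial X;F_t)$. Since $t^3=1$, there is a trilinear form
$$\mu(x,y,z)=\langle x\smile y\smile z,\ [X,\partial X]\rangle\in F .$$
It is alternating because the characteristic is odd. The pair $(V(K),\mu)$ is an isotopy invariant. Forms of this kind have been studied by Nosaka [No].

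**Lemma 5.4.** *Let a circle $\gamma$ meet a diagram of $K$ transversely in $d>0$ points, away from the crossings. Let $A\subset V(K)$ consist of the classes of colourings constant outside $\gamma$, and let $Z$ consist of those constant inside $\gamma$. Then $A+Z$ has codimension at most $d$, and $\mu(A,Z,V(K))=0$.*

**Proof.** A colouring which vanishes at the $d$ points is the sum of one vanishing outside $\gamma$ and one vanishing inside. This proves the first assertion.

The sphere $(\gamma\times\mathbb R)\cup\{\infty\}$ cuts $X$ into two tangle exteriors $X_{\rm in}$ and $X_{\rm out}$. Their fundamental groups, based at $\infty$, are generated by the Wirtinger meridians on the respective sides. Hence $x\in A$ restricts to zero on $X_{\rm out}$, and $y\in Z$ restricts to zero on $X_{\rm in}$. So $x\smile y$ comes from $H^2(X,X_{\rm out}\cup X_{\rm in};F_t\otimes F_t)=0$. $\square$

We now build the grid into $\mu$. The local move used below is a form of the doubled-delta move of Naik and Stanford [NS], and a case of Matveev's Borromean surgery [Ma]. The effect of such surgeries on ordinary cup products is known (compare [CGO]). We include the computation for our coefficients.

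**Lemma 5.5.** *There are an absolute constant $C$ and knots $K_{p,q}$ with the following properties.*

1. *$K_{p,q}$ has a diagram with at most $Cpq$ crossings and pathwidth at most $Cp$.*
2. *There is a linear surjection $\pi:V(K_{p,q})\to F^N$, written $x\mapsto(x_v)$ with $v$ running over the vertices of $\Gamma$. For each edge $\varepsilon=uv$ of $\Gamma$ there is a class $z_\varepsilon$ such that, for all $x,y$,*
$$\mu(x,y,z_\varepsilon)=x_uy_v-x_vy_u .$$

**Proof.** *(i) A connected sum.* Let $J$ be the knot $6_1$. Its Alexander polynomial $2t^2-5t+2$ vanishes at $t=2$, so it has a nonconstant colouring. It is a two-bridge knot, so $\dim V(J)=1$.

Choose a crossing at which a nonconstant colouring $f$ takes different values on the over-arc $a$ and an under-arc $b$. Let $\Delta$ be the crossing disc there, which meets the two strands once each with opposite signs. Suitably oriented, $\partial\Delta$ is conjugate to $ab^{-1}$, and
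$$f(ab^{-1})=f(a)-f(b)\ne0.$$
So evaluation on $\partial\Delta$ is an isomorphism $V(J)\to F$. Changing the path to the base point multiplies this isomorphism by a power of $t$.

Call the vertices of $\Gamma$ and the midpoints of its edges *sites*. They lie on $2p-1$ horizontal lines. Draw a simple closed curve that runs along these lines in turn, alternately rightwards and leftwards, and closes up outside the grid. Tie a small copy $J_s$ of $J$ into it at every site $s$, and call the result $K_0$.

A colouring of $K_0$ gives the same colour to the strands entering and leaving each $J_s$. Hence $V(K_0)=\bigoplus_sV(J_s)$. The values $x_s$ of a class $x$ on the curves $\partial\Delta_s$ are therefore coordinates on $V(K_0)$. Let $(z_s)$ be the corresponding basis.

For $s\ne s'$, Lemma 5.4 applied to a circle around $J_s$ gives $\mu(z_s,z_{s'},\cdot)=0$. Since $\mu$ is alternating, it vanishes identically for $K_0$.

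*(ii) Tying in the grid.* For each edge $\varepsilon=uv$ of $\Gamma$, take parallel copies of the discs $\Delta_u,\Delta_v,\Delta_\varepsilon$. Join their boundaries by a tripod in the knot complement. A thin regular neighbourhood of the discs and the tripod is a ball $B_\varepsilon$.

Identify $B_\varepsilon$ with $D^2\times I$ so that $K_0\cap B_\varepsilon$ lies in three vertical tubes. Each tube contains two oppositely oriented strands, and the meridians of the tubes are parallel to $\partial\Delta_u,\partial\Delta_v,\partial\Delta_\varepsilon$. Tie the three tubes, with zero framings, into the pure braid $(\sigma_1\sigma_2^{-1})^3$, whose closure is the Borromean rings. Doing this for every edge, in disjoint balls, gives a knot $K=K_{p,q}$.

We make the choices once for a horizontal edge and once for a vertical edge, in general position, and repeat them by integer translations. The diagram then shows one of finitely many patterns in each unit square, independently of $p$ and $q$. So it has $O(pq)$ crossings, and each vertical line meets it in $O(p)$ points.

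Order the crossings from left to right. Let the $i$th set consist of the $i$th crossing and all earlier crossings with a neighbour of index at least $i$. This is a path decomposition with sets of size $O(p)$, which proves (1).

*(iii) The cup product.* Let $H_\varepsilon$ and $H'_\varepsilon$ be the exteriors of the three tubes in $B_\varepsilon$, before and after the change. Their boundaries are identified using the framings. The exteriors of $K_0$ and $K$ have the form
$$X_0=Y\cup\bigcup_\varepsilon H_\varepsilon,\qquad X=Y\cup\bigcup_\varepsilon H'_\varepsilon$$
for a common manifold $Y$. Put $W=X_0\cup_YX$.

The tube meridians generate the first homology of both $H_\varepsilon$ and $H'_\varepsilon$, and they have linking number zero with the knot. So $F_t$ extends from $X_0$ to a local system on $W$ which is trivial on every $H_\varepsilon\cup H'_\varepsilon$. Its restriction to $X$ is the local system $F_t$ of $K$.

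The groups $H^1(H_\varepsilon;F)$ and $H^1(H'_\varepsilon;F)$ inject into the cohomology of their common connected boundary. They have the same image, namely the classes vanishing on the three longitudes, because all linking numbers and framings of the tubes are zero. The Mayer–Vietoris sequence now shows that restriction gives isomorphisms
$$V(K_0)\ \cong\ H^1(W;F_t)\ \cong\ V(K).$$
We use them to transfer the coordinates $x_s$ and the basis $(z_s)$ to $V(K)$. As before, these classes lift uniquely to classes relative to the torus $\partial X$.

The closed manifold $T_\varepsilon=H'_\varepsilon\cup(-H_\varepsilon)$ is zero-surgery on the Borromean rings. It is thus a 3-torus, and the tube meridians form a basis of its first homology. In $H_3(W,\partial X;F)$ we have
$$[X]-[X_0]=\sum_\varepsilon[T_\varepsilon].$$
The triple cup product vanishes on $X_0$ by (i), and on a 3-torus it is a determinant. Hence, for $K$,
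$$\mu(x,y,y')=\sum_{\varepsilon=uv}\kappa_\varepsilon
\det\begin{pmatrix}x_u&x_v&x_\varepsilon\\ y_u&y_v&y_\varepsilon\\ y'_u&y'_v&y'_\varepsilon\end{pmatrix}$$
with nonzero constants $\kappa_\varepsilon$. For $y'=z_\varepsilon$ only the term $\kappa_\varepsilon(x_uy_v-x_vy_u)$ survives. Rescale $z_\varepsilon$, and let $\pi$ be the projection onto the vertex coordinates. This proves (2). $\square$

**Theorem 5.6.** *The knots $K_{p,q}$ satisfy $\ell(K_{p,q})\ge p^2q/20$. Consequently there is $\delta>0$ such that, for every $n\ge3$, some knot with crossing number at most $n$ has braid length at least $\delta n^{3/2}$.*

**Proof.** Take any braid word on $b$ strands with closure $K=K_{p,q}$. For $0<i<b$, let $\gamma_i$ be a circle just outside position $i$ and inside the crossings $\sigma_i^{\pm1}$. It meets the diagram in $2e_i$ points, and $e_i>0$ because $K$ is a knot.

Let $A_i$ and $Z_i$ be the subspaces that Lemma 5.4 associates with $\gamma_i$. Thus $Z_i$ consists of the classes of colourings constant in all positions up to $i$. Put $Z_0=V(K)$ and $Z_b=0$, so that $Z_0\supset Z_1\supset\dots\supset Z_b$. We apply Lemma 5.2 to
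$$h_i=\dim\pi(Z_i).$$

*Condition (1).* Let $i$ be narrow, with $0<i<b$, and put $d=2e_i$. Then $d<p/4\le N/8$. The subspace $U=\pi(A_i+Z_i)$ has codimension at most $d$ in $F^N$.

For a vertex $v$, let $\alpha_v$ and $\zeta_v$ be the restrictions of the coordinate $x\mapsto x_v$ to $A_i$ and $Z_i$. Call $v$ *dead* if both are zero. There are at most $d$ dead vertices. By Lemma 5.1 there is a connected set $\Omega$ of vertices, none of them dead, with
$$|\Omega|\ge N-d^2\ge15N/16.$$

For every edge $uv$, Lemmas 5.4 and 5.5 give
$$\alpha_u\otimes\zeta_v=\alpha_v\otimes\zeta_u.$$
Let $u,v\in\Omega$ be adjacent. If $\zeta_u=0$, then $\alpha_u\ne0$, and so $\zeta_v=0$. Likewise $\alpha_u=0$ implies $\alpha_v=0$. If neither vanishes, then $(\alpha_v,\zeta_v)$ is a scalar multiple of $(\alpha_u,\zeta_u)$. Since $\Omega$ is connected, there are three possibilities.

* All $\zeta_v$ with $v\in\Omega$ vanish. Then $h_i\le N-|\Omega|\le N/16$.
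* All $\alpha_v$ with $v\in\Omega$ vanish. Then $\pi(Z_i)$ and $U$ have the same projection to $F^\Omega$. So $h_i\ge|\Omega|-d\ge13N/16$.
* All the pairs $(\alpha_v,\zeta_v)$ with $v\in\Omega$ are proportional. Then $U$ projects to a line in $F^\Omega$, which forces $|\Omega|-d\le1$. This is impossible, since $13N/16>1$.

*Condition (2).* Let $i<j$. Represent the classes of $Z_i$ linearly by colourings that vanish in all positions up to $i$. (For $i=0$, use any linear choice of representatives.) Impose the following $j-i+e_j$ linear conditions:

* the colour vanishes at the top of positions $i+1,\dots,j$;
* the colour vanishes on every strand arriving in position $j+1$ at a letter $\sigma_j^{\pm1}$.

Read the word from the top. At each letter $\sigma_k^{\pm1}$ with $k\le j$, both incoming colours are zero by induction, so both outgoing colours are zero. The colouring therefore vanishes in all positions up to $j$, and its class lies in $Z_j$. Hence
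$$h_i-h_j\le\dim Z_i-\dim Z_j\le j-i+e_j.$$

Lemma 5.2 now gives the first assertion. For the second, take $p=q=\lfloor\sqrt{n/C}\rfloor$ when $n\ge4C$, and use the trefoil for the remaining values of $n$. $\square$

**Corollary 5.7.** *There are $\delta'>0$ and infinitely many prime knots $P$ with $\ell(P)\ge\delta'\,c(P)^{3/2}$.*

**Proof.** Take a knot $K$ with $c(K)\le n$ and $\ell(K)\ge\delta n^{3/2}$, and let $P_1,\dots,P_r$ be its prime summands. Lackenby [La] proved that $\sum c(P_i)\le152\,c(K)$. Also $\ell(K)\le\sum\ell(P_i)$, since two braids placed side by side so as to share one strand give the connected sum of their closures.

Some summand $P$ therefore satisfies
$$\ell(P)\ge\frac{\delta\sqrt n}{152}\,c(P),\qquad c(P)\le152\,n.$$
This gives the inequality with $\delta'=\delta/152^{3/2}$. The ratio $\ell(P)/c(P)$ tends to infinity with $n$, so infinitely many knots arise. $\square$

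**Remarks 5.8.** (1) The knots $K_{p,q}$ have diagrams with $O(pq)$ crossings and pathwidth $O(p)$, and their braid length is at least $p^2q/20$. So Theorem 4.2 is also optimal up to a constant factor, for pathwidths ranging from a constant up to order $\sqrt n$.

(2) We have not optimized the constants. Vogel's bound is smaller than ours for diagrams with few Seifert circles, and his braid has exactly one strand for each circle. We do not know whether length $O(n^{3/2})$ can always be achieved with that number of strands.

## References

[A] J. W. Alexander, *A lemma on systems of knotted curves*, Proc. Nat. Acad. Sci. USA 9 (1923), 93–95.

[BB] J. S. Birman and T. E. Brendle, *Braids: a survey*, in Handbook of Knot Theory, Elsevier, 2005; arXiv:math/0409205.

[BP] Y. Bae and C.-Y. Park, *An upper bound of arc index of links*, Math. Proc. Cambridge Philos. Soc. 129 (2000), 491–500.

[C] P. R. Cromwell, *Embedding knots and links in an open book I: basic properties*, Topology Appl. 64 (1995), 37–58.

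[CGO] T. D. Cochran, A. Gerges and K. Orr, *Dehn surgery equivalence relations on 3-manifolds*, Math. Proc. Cambridge Philos. Soc. 131 (2001), 97–127.

[D] D. Dereniowski, *From pathwidth to connected pathwidth*, SIAM J. Discrete Math. 26 (2012), 1709–1732.

[I] T. Ito, *A quantitative Birman–Menasco finiteness theorem and its application to crossing number*, J. Topol. 15 (2022).

[La] M. Lackenby, *The crossing number of composite knots*, J. Topol. 2 (2009), 747–768.

[LR] S. Lambropoulou and C. P. Rourke, *Markov's theorem in 3-manifolds*, Topology Appl. 78 (1997), 95–122.

[LT] R. J. Lipton and R. E. Tarjan, *A separator theorem for planar graphs*, SIAM J. Appl. Math. 36 (1979), 177–189.

[Ma] S. V. Matveev, *Generalized surgery of three-dimensional manifolds and representations of homology spheres*, Math. Notes 42 (1987), 651–656.

[No] T. Nosaka, *Twisted cohomology pairings of knots III; triple cup products*, Hiroshima Math. J. 50 (2020).

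[NOY] S. No, S. Oh and H. Yoo, *Bisected vertex leveling of plane graphs: braid index, arc index and delta diagrams*, arXiv:1806.09719.

[NS] S. Naik and T. Stanford, *A move on diagrams that generates S-equivalence of knots*, J. Knot Theory Ramifications 12 (2003), 717–724.

[PL] T. de Paiva and Y. Liu, *Polynomial-time algorithms for links*, arXiv:2610.42077.

[V] P. Vogel, *Representation of links by braids: a new algorithm*, Comment. Math. Helv. 65 (1990), 104–113.

[VC] C. A. Van Cott, *Relationships between braid length and the number of braid strands*, Algebr. Geom. Topol. 7 (2007); arXiv:math/0605476.

[Y] S. Yamada, *The minimal number of Seifert circles equals the braid index of a link*, Invent. Math. 89 (1987), 347–356.
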